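\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bW}{\mathbf W}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoalph}{Theorem}
\newtheorem{coralph}[theoalph]{Corollary}
\renewcommand{\thetheoalph}{\Alph{theoalph}}

\begin{document}

\title[Marked Length Spectrum and volume]{Marked Length Spectrum, temporal distance and the volume of nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed manifolds of nonpositive curvature and ask whether their Marked Length Spectrum determines their volume. We prove that it does for real analytic metrics, in every dimension and rank. For smooth metrics of rank one, it determines the volume of the regular set and the Lyapunov exponents of the Liouville measure on that set. Both results come from a rigidity theorem for measurable conjugacies of nonuniformly hyperbolic Reeb flows.
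\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper, we study an inverse problem for closed Riemannian manifolds of nonpositive sectional curvature. On such a manifold, freely homotopic closed geodesics have equal length, and the resulting function on free homotopy classes is the \emph{Marked Length Spectrum}.

When the curvature is negative, the geodesic flow is Anosov, and the spectrum determines it up to a H\"older conjugacy. When the curvature is allowed to vanish, there may be flat strips and flats, and hyperbolicity is at best nonuniform. Our question is the following:
\begin{center}
\emph{Do two closed nonpositively curved manifolds with the same\\ Marked Length Spectrum have the same volume?}
\end{center}
\medskip

\textbf{Marked Length Spectrum and volume.}
Burns and Katok \cite{BK} conjectured that the spectrum determines a negatively curved metric. For surfaces, this was proved by Otal \cite{O} and Croke \cite{C}, and extended to nonpositive curvature by Croke--Fathi--Feldman \cite{CFF}. In higher dimension, Hamenst\"adt \cite{H2} showed that negatively curved manifolds with the same spectrum have the same volume if one of them has a $C^1$ Anosov splitting. Guillarmou--Lefeuvre \cite{GL} proved local rigidity for Anosov metrics of nonpositive curvature. These last two results rest on the Anosov property.
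\medskip

\textbf{Conjugacies of geodesic flows.}
Croke--Kleiner \cite{CK} proved that closed manifolds with $C^1$-conjugate geodesic flows have equal volume. Their argument uses Stokes' formula and does not apply to a conjugacy which is only continuous. In nonpositive curvature, continuous conjugacies were treated in higher rank by Croke--Eberlein--Kleiner \cite{CEK}, which leaves the case of rank one.
\medskip

\textbf{Temporal distance and regularity.}
Feldman--Ornstein \cite{FO} showed that a conjugacy of contact Anosov flows in dimension three is $C^1$. They used the fact that it preserves the \emph{temporal distance}, the time lag around a quadrilateral with stable and unstable sides. Hamenst\"adt \cite{H1} and Gogolev--Rodriguez Hertz \cite{GRH1,GRH2} extended this to contact Anosov flows with $C^1$ splitting in any dimension. We use the same invariant, in a setting where both the splitting and the conjugacy are only measurable.
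\medskip

\textbf{Jets of invariant manifolds.}
Tsujii--Zhang \cite{TZ} and Eskin--Potrie--Zhang \cite{EPZ} studied the jets of one invariant lamination along the other, in normal form coordinates. OpenAI's recent proof of Katok's entropy conjecture \cite{OAI} puts the dynamics on spaces of such jets in normal form, considers the polynomial relations satisfied by the actual leaves, and uses sampling and interpolation. We use these ideas for two flows at once. The only result on normal forms that we need is a theorem of Kalinin--Sadovskaya \cite{KS}; see also Melnick \cite{Me}.

\section{Preliminaries}

Manifolds are connected, and all structures are $C^\infty$ unless otherwise stated.

\subsection{Marked Length Spectrum and rank}

Let $M=X/\Gamma$ be closed and nonpositively curved, with universal cover $X$. Its Marked Length Spectrum is the function $\ell(\gamma):=\min_{p\in X}d(p,\gamma p)$ on $\Gamma$. Two manifolds have \emph{the same Marked Length Spectrum} if some isomorphism of their fundamental groups preserves $\ell$. Being aspherical, they then have the same dimension.

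A vector $v\in SM$, or its geodesic $c_v$, is \emph{regular} if $c_v$ carries no nonzero perpendicular parallel Jacobi field, and \emph{singular} otherwise. If $\dim M\geq2$ and the set $\Reg$ of regular vectors is nonempty, then $M$ has \emph{rank one}. In this case the following facts hold; see \cite{P,BB} and \cite[Section III.3]{B1}.

\begin{itemize}
\item[(R1)] The set $\Reg$ is open, dense and invariant. The restriction of the Liouville measure to it is ergodic, and its Lyapunov exponents transverse to the flow are nonzero.
\item[(R2)] The group $\Gamma$ acts minimally on $\partial X$. The pairs of endpoints of regular geodesics form an open dense subset of $\partial X\times\partial X$. Each such pair is joined by a unique geodesic, which depends continuously on it.
\item[(R3)] If $o\in X$, $c$ is regular, and $\gamma_n^{\pm1}o\to c(\pm\infty)$, then for large $n$ the element $\gamma_n$ has an axis at bounded distance from $o$. Thus $\ell(\gamma_n)=d(o,\gamma_no)+O(1)$.
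\end{itemize}

\subsection{Basic facts on Reeb flows}

Let $\alpha$ be a contact form on a closed manifold $Y$ of dimension $2m+1$. We write $\phi^t$ for its Reeb flow, $\omega:=d\alpha$, and $\vol:=|\alpha\wedge\omega^m|$. For a geodesic flow, $\vol$ is the Liouville measure times a dimensional constant.

At a typical point $x$ of an ergodic measure, the signs of the Lyapunov exponents give a splitting $\ker\alpha_x=E^u\oplus E^c\oplus E^s$. The points whose forward orbits approach that of $x$ exponentially fast form a smooth immersed copy $W^s(x)$ of $E^s$. Reversing time gives $W^u(x)$. By invariance, $\alpha$ vanishes on both manifolds and $\omega$ pairs $E^u$ and $E^s$ perfectly, so $\dim E^u=\dim E^s\leq m$. We denote by $W^*_\rho(x)$ the ball of radius $\rho$ in $W^*(x)$.

A \emph{quadrilateral} is a tuple $(x,y,z,z',y')$ with
$$
y\in W^u(x),\quad y'\in W^s(x),\quad z\in W^s(y),\quad z'\in W^u(y'),\quad z'=\phi^\Delta z .
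$$
The number $\Delta$ is its \emph{temporal distance}. Its \emph{size} is the maximum of $|\Delta|$ and of the four distances, measured in the leaves, that occur in this list.

The \emph{Pesin region} is the set of Lyapunov regular points with $E^c=0$. Up to a set of zero volume, it is a countable union of ergodic components of positive volume \cite{P}. We call the normalized volume $\mu$ on one of them a \emph{hyperbolic component}. Let $f=\phi^T$ with $T>0$, and let $\lambda>0$ be smaller than the positive exponents of $(f,\mu)$. The following facts, and their time reversals, are standard \cite{P,BP,LS}.

\begin{itemize}
\item[(P1)] The conditional measures of $\mu$ on unstable manifolds are equivalent to leaf volume. There is a measurable partition $\xi^u$ whose atom $\xi^u(x)$ is, for almost every $x$, a bounded neighborhood of $x$ in $W^u(x)$.
\end{itemize}
Moreover, there are compact sets $K$ of measure arbitrarily close to $1$, called \emph{blocks}, with local manifolds $W^*_\loc$ of uniform size and constants $C,\delta_0>0$ such that:
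\begin{itemize}
\item[(P2)] For $x\in K$, the map $f^j$ contracts $W^s_\loc(x)$ by $Ce^{-\lambda j}$. Conversely, if $d(f^jx,f^jy)\leq\delta_0e^{-\lambda j}$ for all $j\geq0$, then $y\in W^s_\loc(x)$.
\item[(P3)] For $x,y\in K$ at distance $\rho\leq 2\delta_0$, a unique point $[x,y]\in W^s_\loc(x)$ is carried into $W^u_\loc(y)$ by a short orbit segment. The three legs of the resulting path from $x$ to $y$ have length at most $C\rho$.
\item[(P4)] For $x,x'\in K$ at distance at most $\delta_0$, the holonomy $y\mapsto[x',y]$ from $K\cap W^s_{\delta_0}(x)$ to $W^s_\loc(x')$ distorts leaf volume by a factor at most $C$.
\end{itemize}

\subsection{Normal forms}

\begin{theorem}[Kalinin--Sadovskaya \cite{KS}]\label{normal}
Let $F$ be a diffeomorphism of a closed manifold, with an ergodic invariant probability measure. There are an integer $d_0$ and a measurable family of smooth diffeomorphisms $\mathcal H_p\colon W^u(p)\to E^u(p)$, $\mathcal H_p(p)=0$, with the following property. For almost every $p$, all the maps
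$$
\mathcal H_{F^np}\circ F^n\circ\mathcal H_p^{-1}\quad(n\in\Z),\qquad \mathcal H_q\circ\mathcal H_p^{-1}\quad(q\in W^u(p))
$$
are polynomials of degree at most $d_0$.
\end{theorem}

We may therefore speak of polynomial and analytic functions on a typical leaf. Degrees are computed in the coordinates $\mathcal H_p$ at the base point under consideration.

\begin{lemma}\label{polynomial}
Let $F,G$ be two such systems, and let $p\mapsto\bar p$ be a measurable factor map from $F$ to $G$. Let $g_p\colon(W^u(p),p)\to(W^u(\bar p),\bar p)$ be a measurable family with $g_{Fp}\circ F=G\circ g_p$. Assume that the $g_p$ are either smooth maps defined on whole leaves, or analytic germs. Then almost every $g_p$ is polynomial.
\end{lemma}

\begin{proof}
In normal coordinates, $g_p=Q_n\circ g_{F^{-n}p}\circ P_n$, where $P_n$ and $Q_n$ represent $F^{-n}$ and $G^n$ and have bounded degree. Let $\kappa>0$ be smaller than the positive exponents of $F$. Choose $L$ so that the $d_0$-jets of $G^n$ are $O(e^{Ln})$, and an integer $D>L/\kappa$.

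By recurrence, for infinitely many $n$ the normal coordinates at time $-n$ have bounded $d_0$-jets, and $g_{F^{-n}p}$ has bounded $C^{D+1}$ norm on a ball of fixed radius. Then $Q_n$ has Lipschitz constant $O(e^{Ln})$ on the unit ball, while $P_n$ sends any fixed ball in the domain of $g_p$ into a ball of radius $O(e^{-\kappa n})$. The formula for $g_p$ holds on that fixed ball; for germs, this follows by analytic continuation. Replacing $g_{F^{-n}p}$ by its Taylor polynomial of degree $D$ makes an error $O(e^{(L-D\kappa)n})$. Thus $g_p$ is a limit of polynomials of bounded degree.
\end{proof}

\section{Statement of the results}

\subsection{Nonpositively curved manifolds}

\begin{theoalph}\label{A}
Two closed real analytic manifolds of nonpositive curvature with the same Marked Length Spectrum have the same volume.

The same holds for $C^\infty$ metrics, provided that singular vectors have measure zero in every rank one de Rham factor of the two universal covers.
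\end{theoalph}

In dimension at least three we have $\pi_1(SM)=\pi_1(M)$, so a time-preserving homeomorphism between the geodesic flows identifies the two spectra. Hence the theorem of Croke--Kleiner holds for $C^0$ conjugacies within this class of manifolds.

Theorem \ref{A} is deduced from the following statement, which needs no assumption on singular vectors.

\begin{theoalph}\label{B}
Let $M_1,M_2$ be closed $C^\infty$ manifolds of nonpositive curvature and rank one, with the same Marked Length Spectrum. Then
$$\vol(\Reg_1)=\vol(\Reg_2),$$
and the Liouville measures on these sets have the same Lyapunov exponents, with multiplicities. More precisely, the flows on $\Reg_1$ and $\Reg_2$ are conjugate by a volume-preserving measurable isomorphism. On almost every stable or unstable manifold, it agrees almost everywhere with a $C^\infty$ diffeomorphism.
\end{theoalph}

\begin{remark}
Singular vectors are conjectured to have measure zero on every closed rank one manifold. We do not prove this, so for general $C^\infty$ metrics the equality of the total volumes is conditional on that conjecture. We make no claim that the two manifolds are isometric.
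\end{remark}

\subsection{Measurable conjugacies of Reeb flows}

Let $\phi_1^t,\phi_2^t$ be the Reeb flows of closed contact manifolds $(Y_1,\alpha_1)$, $(Y_2,\alpha_2)$ of the same dimension $2m+1$.

\begin{theoalph}\label{C}
Let $\mu$ be a hyperbolic component of $\phi_1^t$, and $\Omega$ an invariant Borel set of full $\mu$-measure. Let $H\colon\Omega\to Y_2$ be an injective Borel map with $H\circ\phi_1^t=\phi_2^t\circ H$ for all $t$. Assume that
\begin{equation}\label{hyp}
x,y\in\Omega,\ \ y\in W_1^*(x)\quad\Longrightarrow\quad Hy\in W_2^*(Hx),\qquad *\in\{s,u\}.
\end{equation}
Then, after removing a $\mu$-null set from $\Omega$:
\begin{enumerate}
\item for $x\in\Omega$ and $*\in\{s,u\}$, the map $H$ agrees on $\Omega\cap W_1^*(x)$ with a $C^\infty$ diffeomorphism $W_1^*(x)\to W_2^*(Hx)$;
\item $\vol_2(H(S))=\vol_1(S)$ for every Borel set $S\subset\Omega$;
\item $H_*\mu$ is a hyperbolic component with the same Lyapunov exponents as $\mu$.
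\end{enumerate}
\end{theoalph}

We assume no continuity of $H$, no pinching of the exponents, and no hyperbolicity of the second flow. Condition \eqref{hyp} cannot be dropped: geodesic flows in negative curvature are Bernoulli \cite{OW,P}, so their isomorphism class depends only on the entropy. The condition does hold for every H\"older conjugacy. Applying Theorem \ref{C} to each component, in both directions, gives:

\begin{coralph}
A time-preserving bi-H\"older conjugacy between two Reeb flows on closed manifolds identifies their Pesin regions up to sets of zero volume. On these regions it preserves the contact volume and, almost everywhere, the Lyapunov exponents.
\end{coralph}

\subsection*{Organization of the paper}

In Section \ref{sec:quad}, we express the temporal distance in terms of jets and construct small quadrilaterals shared by the two flows. In Section \ref{sec:forms}, we use them to compare the two symplectic forms. Theorem \ref{C} is proved in Section \ref{sec:conj}, and Theorems \ref{B} and \ref{A} in Section \ref{sec:mls}.

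\section{Estimates on small quadrilaterals}\label{sec:quad}

Until the end of Section \ref{sec:conj}, we work in the setting of Theorem \ref{C}. We choose $T>0$ so that $f:=\phi_1^T$ is ergodic for $\mu$, and we set $f_2:=\phi_2^T$ and $\nu:=H_*\mu$. Since $H$ is injective, \eqref{hyp} shows that $\nu$ has some nonzero exponents. We fix $0<\lambda<\Lambda$ such that all positive exponents of $(f,\mu)$ and $(f_2,\nu)$ lie in $(\lambda,\Lambda)$, and an integer $r$ with
\begin{equation}\label{order}
r\lambda>4\Lambda .
\end{equation}

\subsection{Idea of the construction}

The map $H$ sends a quadrilateral to a quadrilateral with the same temporal distance. If the laminations were smooth, the mixed second derivative of $\Delta$ in $y$ and $y'$ would be $\omega$, and we could compare $\omega_1$ and $\omega_2$ by differentiating.

Here $\Delta$ is not a smooth function of $y$ and $y'$. However, up to a very small error, it is a smooth function of the \emph{jets} of $W^s(y)$ and $W^u(y')$. We record these jets for both flows and take their Zariski closure in normal coordinates. On polynomials, a derivative tangent to this closure is a finite linear combination of values at actual jets. The dynamics shrinks these combinations to a small scale, while their coefficients grow at a rate independent of $r$. This allows us to differentiate the identity $\Delta_1=\Delta_2$.

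\subsection{Lifting the dynamics to jets}

Given $k\geq1$, set $G^0:=Y$, and let $G^{j+1}$ be the bundle of $k$-planes in $TG^j$. These are closed manifolds, and diffeomorphisms of $Y$ lift to them. Taking tangent planes $r$ times associates to a $k$-dimensional submanifold $W\ni x$ a point $j^r_xW\in G^r$. This embeds the space $J^r$ of $r$-jets of submanifolds as a subbundle of $G^r\to Y$.

We apply this to $Y_i$ with $k=\dim E_i^u$, and let $F$ be the lift of $f\times f_2$ to $G^r(Y_1)\times G^r(Y_2)$. We write $\pi_i$ for the projection to $Y_i$, and also for its differential. Set
$$
\sigma^+(x):=\big(j^r_xW_1^s(x),\,j^r_{Hx}W_2^s(Hx)\big),\qquad
\sigma^-(x):=\big(j^r_xW_1^u(x),\,j^r_{Hx}W_2^u(Hx)\big).
$$
The measures $\sigma^\pm_*\mu$ are $F$-invariant and ergodic. Let $\bW^+(x)$ be the unstable manifold of $\sigma^+(x)$, and $\bW^-(x)$ the stable manifold of $\sigma^-(x)$. The maps $\pi_1,\pi_2$ send $\bW^+(x)$ into $W^u_1(x)$ and $W_2^u(Hx)$, respectively. Each statement below about the sign $+$ has a counterpart for the sign $-$, obtained by reversing time.

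\begin{lemma}\label{inclination}
For almost every $x$ and almost every $y\in W_1^u(x)$, we have $\sigma^+(y)\in\bW^+(x)$.
\end{lemma}

\begin{proof}
This is the inclination lemma. By \eqref{hyp}, in each factor we have two typical points on one unstable manifold. We work in Lyapunov charts along the backward orbit of the first point, with a small slack $\varepsilon$; the second orbit eventually stays in these charts. A vector which never enters the cone around $E^s$ grows backwards at rate $O(\varepsilon)$. Hence the stable space of the second point eventually lies in that cone, and both stable manifolds are graphs over $E^s$ near their base points.

The inverse map expands $E^s$, and expands $E^c\oplus E^u$ by at most $e^{O(\varepsilon)}$. It therefore contracts the slopes of such graphs. On their $j$-th derivatives, $2\leq j\leq r$, it acts by affine contractions. The coefficients depend smoothly on the base point and on the lower derivatives, with bounds $e^{O(\varepsilon n)}$ at time $-n$. The base points converge exponentially fast. If $\varepsilon$ is small enough, induction on $j$ shows that the derivatives do too.
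\end{proof}

\subsection{The temporal distance as a function of jets}

\begin{lemma}\label{expansion}
Let $x$ be a typical point of an ergodic measure of a Reeb flow. There is a smooth function $\mathcal D(\tau,\tau')$, defined for $r$-jets $\tau$ near $j^r_xW^s(x)$ based on $W^u_\loc(x)$ and $\tau'$ near $j^r_xW^u(x)$ based on $W^s_\loc(x)$, with the following properties.
\begin{enumerate}
\item Consider a quadrilateral $(x,y,z,z',y')$ of small size $\rho$ whose jets lie in the domain of $\mathcal D$. Then
$$\Delta=\mathcal D\big(j^r_yW^s(y),\,j^r_{y'}W^u(y')\big)+O(\rho^r).$$
The constant depends only on $x$ and on bounds for the sizes and $C^{r+1}$ norms of $W_\loc^s(y)$ and $W_\loc^u(y')$.
\item At $(j^r_xW^s(x),j^r_xW^u(x))$, we have $\partial_v\partial_{v'}\mathcal D=\omega(\pi v,\pi v')$ for $v,v'$ tangent to the first and second factors. Here $\pi$ is the projection to $Y$.
\end{enumerate}
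\end{lemma}

\begin{proof}
Choose a flow box centered at $x$, with transversal tangent to $\ker\alpha_x$. In it, $\alpha=dt+\beta$, where $\beta$ is a form on the transversal with $\beta_0=0$ and $d\beta_0=\omega_x$. We project everything to the transversal, and use coordinates $(a,b,c)\in E^u\oplus E^s\oplus E^c$.

The jet $\tau$ is based at a point $p$, and its Taylor polynomial defines a graph $L$ over the variable $b$. Likewise, $\tau'$ is based at a point $p'$ and defines a graph $L'$ over $a$. By the implicit function theorem, there are unique points $q\in L$ and $q'\in L'$ near $0$ with the same coordinates $(a,b)$. We define $\mathcal D$ as the integral of $\beta$ along the loop
$$0\to p\to q\to q'\to p'\to0 .$$
The arc $q\to q'$ is straight. The other four are the lifts of straight segments to the graphs $W^u_\loc(x)$, $L$, $L'$ and $W^s_\loc(x)$. This function is smooth.

Since $\alpha$ vanishes on the leaves, the temporal distance of a quadrilateral is the integral of $\beta$ around its projection. The projected leaves are isotropic, so the choice of arcs within them does not matter. On the relevant balls, $L$ and $L'$ approximate the true leaves to order $O(\rho^{r+1})$ in $C^0$ and $O(\rho^r)$ in $C^1$. Hence $q$ and $q'$ lie within $O(\rho^{r+1})$ of the common projection of $z$ and $z'$, and (1) follows.

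Now let $\epsilon$ be the distance from $(\tau,\tau')$ to the pair of jets at $x$. The points $p,p'$ are $O(\epsilon)$, and so are the slopes of the four graphs along the loop. Thus the loop is within $O(\epsilon^2)$, in $C^1$, of the parallelogram spanned by $p$ and $p'$. It follows that $\mathcal D=\omega_x(p,p')+O(\epsilon^3)$, which gives (2).
\end{proof}

We apply the lemma at $x$ and at $Hx$, and compose with local fiberwise retractions $G^r\to J^r$. This gives smooth functions $\mathcal D_1,\mathcal D_2$ near $(\sigma^+(x),\sigma^-(x))$ in $\bW^+(x)\times\bW^-(x)$. At that point,
\begin{equation}\label{hessian}
\partial_v\partial_{v'}\mathcal D_i=\omega_i(\pi_iv,\pi_iv'),\qquad i=1,2.
\end{equation}

\subsection{Quadrilaterals which are small for both flows}

As $H$ is only measurable, the image of a small quadrilateral need not be small. We therefore choose quadrilaterals at random. Fix partitions $\xi^u,\xi^s$ as in (P1). A \emph{triple of depth $n$} is obtained by drawing $x$ according to $\mu$, and then drawing $y$ and $y'$ independently from the conditional measures on
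$$f^{-n}\big(\xi^u(f^nx)\big)\qquad\text{and}\qquad f^n\big(\xi^s(f^{-n}x)\big).$$
Each of $x,y,y'$ has law $\mu$. The laws of $(f^nx,f^ny)$ and $(f^{-n}x,f^{-n}y')$ do not depend on $n$.

\begin{lemma}\label{random}
With probability tending to $1$ as $n\to\infty$, a triple of depth $n$ extends to a quadrilateral $(x,y,z,z',y')$ with vertices in $\Omega$, such that both it and its image under $H$ have size at most $e^{-\lambda n/2}$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$, a block $K$ of measure greater than $1-\varepsilon$, and $\delta>0$ small in terms of $K$. Choose $n_0$ large, then $L$ large, and put $k:=n-n_0$. With probability at least $1-10\varepsilon$, the following event $\mathcal G$ occurs:
\begin{itemize}
\item the images of $x,y,y'$ under $f^{-k}$, $\mathrm{id}$ and $f^k$ lie in $K$;
\item $f^ky\in W^u_\delta(f^kx)$ and $f^{-k}y'\in W^s_\delta(f^{-k}x)$;
\item given $x$, the densities of the laws of $f^ky$ and $f^{-k}y'$ with respect to leaf volume are at most $L$ at these points.
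\end{itemize}
On $\mathcal G$, properties (P2) and (P3) give a quadrilateral with $z=[y,y']$, of size $O(\delta e^{-\lambda k})$.

For $0\leq j\leq k$, we follow the path $y,x,y',z',z$ at time $j-k$ and obtain
$$d(f^{j-k}y,f^{j-k}z)=O(\delta e^{-\lambda j}).$$
The same bound holds for $j\geq k$, by contraction of $W^s_\loc(y)$. By (P2), we get $f^{-k}z\in W^s_\loc(f^{-k}y)$, and hence $f^{-k}z=[f^{-k}y,f^{-k}y']$.

Given $(x,y)$, property (P4) now shows that on $\mathcal G$ the point $f^{-k}z$ has density at most $CL$ in $W^s_\loc(f^{-k}y)$. Since $f^{-k}y$ has law $\mu$, the law of $(f^{-k}y,f^{-k}z)$, restricted to $\mathcal G$, is dominated by the finite measure
$$CL\int_K\delta_w\otimes\vol_{W^s_\loc(w)}\,d\mu(w),$$
which does not depend on $n$. Almost every pair $(w,w')$ for this measure lies in $\Omega\times\Omega$. By \eqref{hyp}, the leaf distance between $f_2^kHw$ and $f_2^kHw'$ is at most $e^{-\lambda k}$ for all large $k$. By dominated convergence, outside a subset of $\mathcal G$ of probability $o(1)$, we have $z\in\Omega$ and the side from $Hy$ to $Hz$ has length at most $e^{-\lambda k}$.

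The side from $Hy'$ to $Hz'$ is treated in the same way, using time $+k$. For the two sides at $Hx$, we use directly that the laws of $(f^kx,f^ky)$ and $(f^{-k}x,f^{-k}y')$ are fixed. Since $\varepsilon$ was arbitrary, the lemma follows.
\end{proof}

\section{Comparison of the symplectic forms}\label{sec:forms}

\subsection{The Zariski closure of the jets}

We apply Theorem \ref{normal} to $F$. Let $I^+(x)$ be the ideal of polynomials on $\bW^+(x)$ which vanish at $\sigma^+(y)$ for almost every $y\in W_1^u(x)$. This makes sense by Lemma \ref{inclination}. Let $V^+(x)$ be its zero set. Both objects are equivariant and depend only on the leaf $W^u_1(x)$.

The ideal is finitely generated, so $\sigma^+(y)\in V^+(x)$ for almost every $y\in W_1^u(x)$. Hence $I^+(x)$ is the full ideal of $V^+(x)$, and $\sigma^+(x)\in V^+(x)$ almost surely. Set
$$T_x^+:=\{v\in T_{\sigma^+(x)}\bW^+(x):\ \partial_vP=0\text{ for all }P\in I^+(x)\}.$$
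This measurable bundle is $DF$-invariant. By ergodicity, its codimension is almost everywhere equal to a constant $c$.

\begin{lemma}\label{onto}
For almost every $x$, the set $V^+(x)$ is an analytic manifold near $\sigma^+(x)$, with tangent space $T_x^+$. Moreover, $\pi_1T^+_x=E^u_1(x)$.
\end{lemma}

\begin{proof}
Consider the Jacobian matrix of a set of generators of $I^+(x)$. Its minors of size $c+1$ vanish at almost every $\sigma^+(y)$, so they belong to $I^+(x)$. Thus $c$ is the maximal rank of this matrix on $V^+(x)$. By Whitney's theorem \cite{W}, the points of maximal rank form an analytic manifold $V^\circ$ of codimension $c$. This proves the first assertion.

By Sard's theorem, almost every $y\in W_1^u(x)$ is a regular value of $\pi_1\colon V^\circ\to W_1^u(x)$. For almost every $y$, the point $\sigma^+(y)$ lies in $V^\circ$ above $y$, so $\pi_1T_y^+=E_1^u(y)$. We conclude by (P1).
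\end{proof}

\begin{prop}\label{key}
For almost every $x$, and for all $v\in T^+_x$ and $v'\in T^-_x$,
$$\omega_1(\pi_1v,\pi_1v')=\omega_2(\pi_2v,\pi_2v').$$
\end{prop}

\subsection{Proof of Proposition \ref{key}}

Being invariant, $T^\pm$ is the sum of its intersections with the Oseledets spaces of $F$. The maps $\pi_i$ send an Oseledets space into the one with the same exponent. They therefore vanish on those whose exponent has modulus at least $\Lambda$. So we may assume that, for large $n$,
\begin{equation}\label{growth}
\|DF^nv\|\leq e^{\Lambda n},\qquad\|DF^{-n}v'\|\leq e^{\Lambda n}.
\end{equation}
Let $\kappa>0$ be smaller than the moduli of all nonzero exponents of $\sigma^\pm_*\mu$. Fix an integer $D$ with $D\kappa>2\Lambda$, and let $d_0$ be a degree bound in Theorem \ref{normal} for both signs.
\medskip

\emph{Step 1: derivatives as finite sums.} For a typical point $w$, consider the finite-dimensional space of polynomials of degree at most $d_0D$ on $\bW^+(w)$. Those which vanish at $\sigma^+(y)$ for almost every $y\in W^u_R(w)$ form a subspace that decreases with $R$. It is therefore contained in $I^+(w)$ for some $R=R(w)$. Replacing $\xi^u$ by $f^j\xi^u$ with $j$ large, we may assume that $\xi^u(w)$ contains this ball with probability at least $0.99$.

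Draw $w$ according to $\mu$, and $w_1,\dots,w_N$ independently from the conditional measure on $\xi^u(w)$. If $N$ is large, then with probability at least $0.95$, every polynomial of our space that vanishes at all the $\sigma^+(w_i)$ lies in $I^+(w)$. For $u\in T_w^+$, the functional $\partial_u$ vanishes on $I^+(w)$, so it is then a combination of these evaluations. Hence there is $B$ such that, with probability at least $0.9$, every $u\in T^+_w$ admits coefficients $c_i$ with
\begin{equation}\label{sum}
\partial_uP=\sum_{i=1}^Nc_iP(\sigma^+(w_i))\quad\text{whenever }\deg P\leq d_0D,\qquad|c_i|\leq B\|u\|.
\end{equation}
We arrange the same for the sign $-$. The partitions and the numbers $N,B$ are now fixed.
\medskip

\emph{Step 2: passing to a small scale.} Draw $x$, and then independent points $y_1,\dots,y_N$ and $y'_1,\dots,y'_N$, so that each $(x,y_i,y'_l)$ is a triple of depth $n$. For all large $n$, the following properties hold together with probability at least $1/2$.
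\begin{enumerate}
\item[(a)] Formula \eqref{sum} holds for $w=f^nx$ and $w_i=f^ny_i$. Its counterpart holds for $f^{-n}x$ and the points $f^{-n}y'_l$.
\item[(b)] The points $\sigma^+(y_i)$ and $\sigma^-(y'_l)$ lie within $e^{-\kappa n}$ of $\sigma^+(x)$ and $\sigma^-(x)$, in $\bW^+(x)$ and $\bW^-(x)$ respectively.
\item[(c)] All the triples $(x,y_i,y'_l)$ satisfy the conclusion of Lemma \ref{random}.
\item[(d)] The sizes and $C^{r+1}$ norms of the local manifolds at $y_i,y_l',Hy_i,Hy'_l$ satisfy bounds independent of $n$.
\end{enumerate}
Indeed, (a) fails with probability at most $0.2$. Property (b) follows from Lemma \ref{inclination}, because the laws of $(f^nx,f^ny_i)$ and $(f^{-n}x,f^{-n}y_l')$ are fixed. Thus (b) and (c) fail with probability $o(1)$. Each point has law $\mu$, so the bounds in (d) can be chosen to fail with probability at most $0.1$.

Consequently, the set of points $x$ that admit such a configuration for infinitely many $n$ has measure at least $1/2$. We fix a typical point $x$ in this set; constants may now depend on $x$.
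\medskip

\emph{Step 3: differentiating the temporal distance.} Transport by $F^n$ turns a polynomial of degree at most $D$ into one of degree at most $d_0D$. We apply (a) to $DF^nv$ and $DF^{-n}v'$. By \eqref{growth}, we obtain coefficients $|c_i|,|c'_l|\leq Be^{\Lambda n}$ such that the functional
$$\mathcal S_n(P):=\sum_{i,l}c_ic'_l\,P\big(\sigma^+(y_i),\sigma^-(y'_l)\big)$$
equals $\partial_v\partial_{v'}P$ for every polynomial $P$ of degree at most $D$ on $\bW^+(x)\times\bW^-(x)$.

Put $\mathcal E:=\mathcal D_1-\mathcal D_2$. By (b) and Taylor's formula,
$$\mathcal S_n(\mathcal E)=\partial_v\partial_{v'}\mathcal E+O\big(e^{(2\Lambda-D\kappa)n}\big).$$
On the other hand, $H$ commutes with the flows, so each quadrilateral in (c) has the same temporal distance as its image. By (d) and Lemma \ref{expansion}, the values of $\mathcal E$ in the sum are $O(e^{-r\lambda n/2})$. Hence
$$\mathcal S_n(\mathcal E)=O\big(e^{(2\Lambda-r\lambda/2)n}\big).$$
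Both errors tend to zero, by the choice of $D$ and by \eqref{order}. Thus $\partial_v\partial_{v'}\mathcal E=0$, which by \eqref{hessian} is the required identity at $x$. The set of points where the identity holds is invariant and has positive measure, so it has full measure. \qed

\begin{corollary}\label{linear}
The measure $\nu$ is hyperbolic. For almost every $x$ there are isomorphisms $A_x^*\colon E_1^*(x)\to E_2^*(Hx)$, $*\in\{s,u\}$, such that $\pi_2=A^u_x\pi_1$ on $T^+_x$, $\pi_2=A^s_x\pi_1$ on $T^-_x$, and
$$\omega_2(A^u_xe,A^s_xe')=\omega_1(e,e'),\qquad e\in E^u_1(x),\ e'\in E_1^s(x).$$
The measures $\mu$ and $\nu$ have the same Lyapunov exponents.
\end{corollary}

\begin{proof}
By Lemma \ref{onto}, the pairing in Proposition \ref{key} has rank $m$. Since $\dim E_2^u=\dim E_2^s\leq m$, both dimensions equal $m$, and $\pi_2$ maps $T^+$ and $T^-$ onto $E_2^u$ and $E_2^s$. The kernel of the pairing in $T^\pm$ is then equal both to $T^\pm\cap\ker\pi_1$ and to $T^\pm\cap\ker\pi_2$. This defines $A^u$ and $A^s$. They intertwine the two derivative cocycles, and a measurable isomorphism of cocycles preserves Lyapunov exponents.
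\end{proof}

\section{Consequences on the conjugacy}\label{sec:conj}

\subsection{Smoothness along the leaves}

\begin{prop}\label{leaves}
For almost every $x$, the map $H$ agrees almost everywhere on $W^u_1(x)$ with a smooth diffeomorphism $g_x^u\colon W_1^u(x)\to W_2^u(Hx)$. It satisfies $g_x^u(x)=Hx$ and $D_xg_x^u=A_x^u$. The same holds for stable manifolds.
\end{prop}

\begin{proof}
By Lemma \ref{polynomial}, the maps $\pi_1,\pi_2$ are polynomial on $\bW^+(x)$. Form the Jacobian matrix of their components together with generators of $I^+(x)$. By Corollary \ref{linear}, it has rank $c+m$ at almost every $\sigma^+(y)$. Its larger minors thus lie in $I^+(x)$. So, on the manifold $V^+(x)$ near $\sigma^+(x)$, the map $(\pi_1,\pi_2)$ has rank at most $m$, while $\pi_1$ has rank $m$. It follows that $\pi_2=g_x\circ\pi_1$ there, for a unique analytic germ $g_x$ with $g_x(x)=Hx$ and $D_xg_x=A^u_x$.

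These germs are equivariant. By Lemma \ref{polynomial} they are polynomial, so they extend to an equivariant family of maps on whole leaves.

In a triple of depth $n$, the point $\sigma^+(y)$ lies in $V^+(x)$ and tends to $\sigma^+(x)$ in probability. Hence the probability that $Hy=g_x(y)$ tends to $1$. By equivariance, this probability is the same for all $n\in\Z$, so it equals $1$. Letting $n\to-\infty$, we obtain $H=g_x$ almost everywhere on $W_1^u(x)$.

Finally, by recurrence there are infinitely many $n$ for which $g_{f^{-n}x}$ is a diffeomorphism on a ball of fixed radius, with image containing a ball of fixed radius. Backward iterates bring any compact subset of either leaf into these balls. Thus $g_x$ is a global diffeomorphism.
\end{proof}

We replace $\Omega$ by the set of its points $x$ such that, on both leaves through $x$, the map $H$ agrees with a diffeomorphism almost everywhere and at $x$. This set is invariant under the flow and has full measure. Two of its points on the same leaf give the same diffeomorphism, by continuity. This proves assertion (1) of Theorem \ref{C}.

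\subsection{Preservation of volume}

Let $A_x\colon T_xY_1\to T_{Hx}Y_2$ be the linear map which extends $A_x^u$ and $A_x^s$ and sends the first Reeb vector to the second. By Corollary \ref{linear}, it pulls back $\alpha_2\wedge\omega_2^m$ to $\alpha_1\wedge\omega_1^m$.

By Lusin's theorem, there is a block $K\subset\Omega$ of measure close to $1$ on which $H$ and $A$ are continuous, and on which the maps $g^u_x,g^s_x$ have uniform local $C^2$ bounds. Fix $\eta>0$, small in terms of the constants of $K$. By the Lebesgue density theorem on the leaves, there are $\rho_0>0$ and a compact set $K'\subset K$, of almost the same measure, with the following property: for $x\in K'$ and $\rho\leq\rho_0$, the set $K$ fills a proportion at least $1-\eta$ of $W^u_\rho(x)$.

Let $x,x'\in K'$ be at a small distance $\rho$. By the time reversals of (P3) and (P4), stable holonomy sends $K\cap W^u_\rho(x)$ onto a subset of $W^u_{2C\rho}(x')$ whose leaf volume is at least a fixed multiple of $\rho^m$. If $\eta$ is small enough, this subset meets $K$. We thus find
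$$y\in K\cap W^u_\rho(x),\qquad y'\in K\cap W^u_{2C\rho}(x'),\qquad|t|\leq2C\rho,$$
with $\phi_1^ty'\in W^s_{2C\rho}(y)$.

All the vertices of the path $x,y,\phi_1^ty',y',x'$ lie in $\Omega$. Along its four legs, $H$ is given by $g_x^u$, by $g_y^s$, by the flow, and by $g^u_{x'}$. We add the four Taylor expansions in local charts and use the continuity of $A$ on $K$. This gives, uniformly on $K'$,
$$Hx'-Hx=A_x(x'-x)+o(\rho).$$
By Whitney's extension theorem, $H|_{K'}$ is locally the restriction of a $C^1$ map with derivative $A$ on $K'$. Its Jacobian is $1$ there, and $H$ is injective. Hence $\vol_2(H(S))=\vol_1(S)$ for every Borel set $S\subset K'$.

Countably many such sets $K'$ cover $\Omega$ up to a $\mu$-null set, which proves assertion (2). In particular, $\nu$ is the normalized volume on a set of positive volume. With Corollary \ref{linear}, this gives assertion (3) and completes the proof of Theorem \ref{C}. \qed

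\section{Consequences on the Marked Length Spectrum}\label{sec:mls}

\subsection{The case of rank one}

Let $M_i=X_i/\Gamma$ be as in Theorem \ref{B}, and fix points $o_i\in X_i$. We construct a map to which Theorem \ref{C} applies. The first step is known for general actions with contracting elements \cite{WXY}; we include the short proof in our case.

\begin{lemma}\label{rough}
There is $C$ such that $|d_1(o_1,\gamma o_1)-d_2(o_2,\gamma o_2)|\leq C$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Otherwise we may assume, by symmetry, that $d_1(o_1,\gamma_no_1)-d_2(o_2,\gamma_no_2)\to+\infty$ and that $\gamma_n^{\pm1}o_1\to\zeta^\pm\in\partial X_1$. By (R2), there are $a,b\in\Gamma$ such that $b^{-1}\zeta^-$ and $a\zeta^+$ are joined by a regular geodesic. By (R3),
$$\ell_1(a\gamma_nb)=d_1(o_1,\gamma_no_1)+O(1).$$
On the other hand, $\ell_2(a\gamma_nb)\leq d_2(o_2,\gamma_no_2)+O(1)$. This contradicts $\ell_1=\ell_2$.
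\end{proof}

\begin{lemma}\label{boundary}
There is an equivariant homeomorphism $\zeta\mapsto\hat\zeta$ from $\partial X_1$ to $\partial X_2$. It is covered by an equivariant Borel bijection $b\mapsto\hat b$ between Busemann functions, which commutes with the addition of constants.
\end{lemma}

\begin{proof}
Two Busemann functions whose difference is bounded have the same center. Indeed, along a ray towards the first center, the second function is convex and $1$-Lipschitz, and has asymptotic slope $-1$. Its slope is therefore identically $-1$, so the ray also points to the second center.

Let $b_\zeta$ be the Busemann function centered at $\zeta$ that vanishes at the base point. If $\gamma_no_1\to\zeta$ and, along a subsequence, $\gamma_no_2\to\hat\zeta$, then Lemma \ref{rough} gives
$$|b_\zeta(\gamma o_1)-b_{\hat\zeta}(\gamma o_2)|\leq2C\qquad\text{for all }\gamma\in\Gamma.$$
By the first paragraph and cocompactness, the boundedness of this difference determines each of $\zeta,\hat\zeta$ from the other. We obtain an equivariant bijection with closed graph, hence a homeomorphism.

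For $b$ centered at $\zeta$, we let $\hat b$ be the unique Busemann function centered at $\hat\zeta$ with $\sup_\gamma\big(\hat b(\gamma o_2)-b(\gamma o_1)\big)=0$. This rule has the required properties.
\end{proof}

For $v\in SX_i$, let $b_v^\pm$ be the Busemann functions centered at $c_v(\pm\infty)$ that vanish at $c_v(0)$. The \emph{stable horosphere} of $v$ is the set of vectors $w$ with $b_w^+=b_v^+$. It contains $W^s(v)$. The unstable horosphere is defined with $b^-$.

\begin{lemma}\label{horosphere}
Let $\nu$ be an ergodic measure for the geodesic flow of a closed rank one manifold, with $\nu(\Reg)=1$. For $\nu$-almost every $v$, the stable and unstable horospheres of $v$ coincide with $W^s(v)$ and $W^u(v)$.
\end{lemma}

\begin{proof}
For $w$ in the stable horosphere of $v$, the function $d(t):=d(c_v(t),c_w(t))$ is convex and nonincreasing. Fix a regular vector $u$ in the support of $\nu$, and an integer $R$. We claim that there are a neighborhood $U$ of $u$, a time $\tau>0$ and $\theta<1$ such that
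$$v\in U,\ \ d(-\tau)\leq R\quad\Longrightarrow\quad d(\tau)\leq\theta\,d(-\tau).$$
If not, there are pairs $(v_j,w_j)$ with $v_j\to u$, and times $\tau_j\to\infty$, such that $0<d_j(-\tau_j)\leq R$ and $d_j(\tau_j)/d_j(-\tau_j)\to1$. We may assume that $d_j(0)$ converges. If its limit is positive, we obtain a geodesic parallel to $c_u$ through another point of the same horosphere, and hence a flat strip. If its limit is zero, the rescaled differences converge to a Jacobi field of constant norm $1$ along $c_u$. This field is tangent to the horosphere, hence perpendicular, and it is parallel because the curvature is nonpositive. Both cases contradict the regularity of $u$.

The forward orbit of almost every $v$ visits $U$ with positive frequency. Thus $d(t)$ decays exponentially whenever $d(0)\leq R$, and so does the distance in $SX$. We conclude by letting $R\to\infty$ and by reversing time.
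\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mu$ be the normalized Liouville measure on $\Reg_1$; it is a hyperbolic component by (R1). Consider the regular vectors $v\in SX_1$ whose endpoints are sent by Lemma \ref{boundary} to the endpoints of a regular geodesic $\hat c$ of $X_2$. By (R2), they form a nonempty open invariant set, which therefore has full $\mu$-measure in $SM_1$.

For such $v$, let $Hv$ be the tangent vector to $\hat c$ at the point where $\widehat{b_v^+}$ vanishes. The map $H$ is Borel and injective, and it commutes with $\Gamma$ and with the flows. Since $b^+_{Hv}=\widehat{b^+_v}$, it sends stable horospheres into stable horospheres.

The difference $b^-_{Hv}-\widehat{b^-_v}$ is a constant function on $X_2$. Its value is invariant under $\Gamma$ and under the flow, so by ergodicity it does not depend on $v$ in an invariant set of full measure. On this set, $H$ also sends unstable horospheres into unstable horospheres.

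By Lemma \ref{horosphere}, applied to $H_*\mu$, condition \eqref{hyp} holds on an invariant set of full measure. Theorem \ref{C} shows that $H$ preserves volume, and that $H_*\mu$ is a hyperbolic component contained in $\Reg_2$. By (R1), this component is all of $\Reg_2$. The remaining assertions are part of Theorem \ref{C}.
\end{proof}

\subsection{Manifolds of arbitrary rank}

\begin{proof}[Proof of Theorem \ref{A}]
We first recall why singular vectors have measure zero for an analytic metric of rank one. In a parallel frame along $c_v$, let $R_t$ be the operator $R(\cdot,\dot c_v)\dot c_v$ on $v^\perp$. The vector $v$ is singular exactly when the operators $R_t$ have a common nonzero kernel. They are semidefinite and analytic in $t$, so this happens exactly when $\det\int_0^1R_t\,dt=0$. This determinant is an analytic function of $v$ which is not identically zero, so its zero set is null. It thus suffices to prove the second assertion of the theorem.

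We argue by induction on the dimension. We may pass to corresponding finite covers, since this preserves both the hypotheses and the ratio of the volumes.
\medskip

\emph{Euclidean factors.} Write $X_i=\R^{k_i}\times X_i'$, where $X_i'$ has no Euclidean factor. By Eberlein \cite{E1}, after passing to a finite cover we have the following. The group $\Gamma$ acts on $\R^{k_i}$ by translations $\tau_i(\gamma)$. Its center $Z$ acts trivially on $X_i'$ and as a lattice on $\R^{k_i}$. The quotient $M_i':=X'_i/(\Gamma/Z)$ is a closed manifold with fundamental group $\Gamma/Z$. In particular $k_1=k_2$, and
$$\vol(M_i)=\vol\big(\R^{k_i}/\tau_i(Z)\big)\,\vol(M_i').$$
Let $\ell'_i$ be the spectrum of $M'_i$. For $z\in Z$ and $\gamma\in\Gamma$, we have
$$\ell_i(z\gamma)^2=|\tau_i(z)+\tau_i(\gamma)|^2+\ell'_i(\gamma Z)^2 .$$
This is a quadratic polynomial in $z$. Its quadratic part determines the volume of the flat torus, and its minimum over $Z\otimes\R$ is $\ell'_i(\gamma Z)^2$. Thus the tori have equal volume, and $M_1',M_2'$ have the same spectrum. If $k_1>0$, we conclude by induction.
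\medskip

\emph{Products.} We may now assume that there is no Euclidean factor, so that every finite index subgroup of $\Gamma$ has trivial center. Suppose that one of them is a nontrivial direct product. By the splitting theorem of Gromoll--Wolf and Lawson--Yau \cite{LY}, both corresponding covers split as Riemannian products according to this decomposition. The corresponding factors have the same spectrum, and we conclude by induction.
\medskip

\emph{Irreducible manifolds.} In the remaining case, rank rigidity \cite{B2,BS,E2} shows that each $M_i$ either has rank one or is an irreducible locally symmetric space of higher rank. If both have rank one, then singular vectors are negligible, and Theorem \ref{B} gives $\vol(SM_1)=\vol(SM_2)$, as required.

Suppose instead that $M_1$, say, is locally symmetric of higher rank. By the Gromov--Eberlein extension of Mostow rigidity \cite{BGS,E2}, the given isomorphism is induced by an isometry, once the distances in the de Rham factors of $X_1$ are multiplied by suitable constants $a_j>0$. Equality of the spectra gives $\sum_j(a_j^2-1)|v_j|^2=0$ for each periodic vector $v=(v_j)_j$ of $SM_1$. Periodic vectors are dense for a closed locally symmetric space of noncompact type. Hence all $a_j$ equal $1$, and the volumes agree.
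\end{proof}

\end{document}
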